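\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thrm}{Theorem}[subsection]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thrm]{Remark}
\newtheorem{exm}[thrm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The Banach indicatrix and harmonic polynomials]{The Banach indicatrix and zeros of harmonic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a harmonic polynomial $p+\bar q$ with $\deg p=n>m=\deg q\ge 1$ has at most $Cm^4\log(2m)\,n$ zeros. For every fixed $m$ the maximal number of zeros is therefore of order $n$, as predicted by Wilmshurst. Linear bounds for rational harmonic functions and for polyanalytic polynomials are obtained as well.
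\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Harmonic polynomials}
Let $p$ and $q$ be complex polynomials of degrees $n>m\ge1$. The question of how many solutions the equation
\[
p(z)+\overline{q(z)}=0
\]
can have goes back to Sheil-Small. Denote the maximal number by $V(n,m)$. Wilmshurst \cite{W} showed that the solutions are isolated, deduced $V(n,m)\le n^2$ from B\'ezout's theorem, and found examples with $n^2$ solutions for $m=n-1$. He conjectured that $V(n,m)\le 3n-2+m(m-1)$. In particular, for fixed $m$ the growth in $n$ should be linear.

The case $m=1$ was settled by Khavinson and \'Swi\c{a}tek \cite{KS}, and their bound $3n-2$ is sharp \cite{Ge}. Khavinson and Neumann \cite{KN} extended the method to the equation $r(z)=\bar z$ with rational $r$, which describes gravitational lensing by point masses. Both proofs treat the sense-reversing zeros as attracting fixed points and apply Fatou's theorem. For $m\ge2$ the map to be iterated is multivalued, and this argument does not apply.

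Subsequent work on larger $m$ has produced lower bounds. Lee, Lerario and Lundberg \cite{LLL} disproved Wilmshurst's formula for $m=n-3$ and proposed the bound $2m(n-1)+n$, which is again linear in $n$. Further examples were given in \cite{KLS}, and Lundberg \cite{Lu} proved that $V(n,m)\ge n\sqrt m$. The linear growth conjecture itself has remained open. We know of no earlier upper bound of smaller order than $n^2$ for any fixed $m\ge2$.

The purpose of this paper is to prove linear growth for all $m$, with a constant that is polynomial in $m$ (Theorem \ref{thm:poly}). The proof involves no iteration, and it applies to pairs of meromorphic functions on any compact Riemann surface.

\subsection{Persistence and the Banach indicatrix}
Our scheme of counting has a parallel in the work of I.~Polterovich, L.~Polterovich and Stojisavljevi\'c \cite{PPS}, which builds on \cite{PS}. They bound the total length of the persistence barcode of a function on a surface by the integral of its Banach indicatrix, the number of components of a level set. A feature which survives through a definite range of levels uses up a definite part of this integral, so there are few such features.

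For a holomorphic function $\varphi$ on a surface $U$, the \emph{Banach indicatrix} $\beta(w,\varphi)$ is the number of points of $\varphi^{-1}(w)$. The area of $U$ in the metric $|d\varphi|/\delta(\varphi)$, where $\delta$ is a positive weight, equals
\begin{equation}\label{eq:area}
\int_{\C}\beta(w,\varphi)\,\delta(w)^{-2}\,dA(w).
\end{equation}
We shall bound the number of zeros by integrals of this form.

The obstacle is that the zeros of $h=p+\bar q$ need not persist. In Example \ref{exm:lower} below, many of them merge in the sublevel sets of $|h|$ at an arbitrarily low level. We therefore complexify the equation, and study the sublevel sets of a normalized residual $\Phi$ whose logarithm is subharmonic. Now zeros may merge but cannot cancel: each of them contributes a unit of harmonic measure to a level curve $\{\Phi=\eta\}$, where $\eta$ is an absolute constant. A unit of measure on this curve requires a definite area in the sublevel set $\{\Phi<20\eta\}$. The main observation (Proposition \ref{prop:ind}) is that the relevant components of this set have Banach indicatrix at most $m^2$, independently of $n$.

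With \cite{PPS} this scheme shares the use of sublevel sets and of an integral of an indicatrix. Holomorphic zeros were counted inside components of sublevel sets in \cite{BPPSS}. Treating an algebraic curve as a union of graphs away from its ramification is familiar from the theory of laminar currents, see \cite{Du}. Apart from this we use Koebe's theorems \cite{Po} and standard properties of harmonic measure and planar Brownian motion \cite{GM}.

\subsection{Main results}
Throughout the paper, $C$ and $c$ denote positive absolute constants, which may change from line to line.

\begin{thrm}\label{thm:poly}
For all $n>m\ge1$,
\[
V(n,m)\le C\,m^4\log(2m)\cdot n .
\]
\end{thrm}

Since the zeros are isolated \cite{W}, this is the case $S=\widehat\C$, $f=p$, $g=-q$ of the following statement.

\begin{thrm}\label{thm:main}
Let $f$ and $g$ be meromorphic functions of degrees $n\ge m\ge1$ on a compact connected Riemann surface $S$ of genus $\gamma$. Then the equation
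\begin{equation}\label{eq:main}
f(z)=\overline{g(z)}
\end{equation}
has at most $C\,m^4\log(2m)\,(n+\gamma)$ isolated solutions.
\end{thrm}

\begin{exm}\label{exm:lower}
A variant of Wilmshurst's construction shows that $V(n,m)\ge mn$. Put $R(z)=e^{i\vartheta}(z-z_0)^n$ and $h=z^m-\bar z^m+\epsilon R$ with $\epsilon>0$. The zeros of $h$ are the solutions of
\[
\Re R=0,\qquad 2\Im z^m+\epsilon \Im R=0 .
\]
At $\epsilon=0$ these equations define $n$ lines through $z_0$ and $m$ lines through the origin. For generic $\vartheta$ and $z_0$ the lines meet transversally at $mn$ points, and these solutions survive for small $\epsilon$. Hence the order of $n$ in Theorem \ref{thm:poly} is optimal.
\end{exm}

\begin{rem}
We do not determine the dependence on $m$. Theorem \ref{thm:poly} improves on B\'ezout's bound when $n>Cm^4\log(2m)$, and it does not yield the precise inequality proposed in \cite{LLL}.
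\end{rem}

\section{Applications to polyanalytic equations}

\subsection{Polynomials in $z$ and $\bar z$}
For $S=\widehat\C$, Theorem \ref{thm:main} covers rational harmonic functions, and also the logharmonic equations $p\bar q=w$ with $w\ne0$. Surfaces of higher genus allow us to treat equations in which $z$ and $\bar z$ are not separated.

\begin{cor}\label{cor:poly}
Let $P(z,w)$ be a nonzero polynomial of degree at most $n$ in $z$ and at most $m$ in $w$, where $n\ge m\ge1$. Then $P(z,\bar z)$ has at most $Cm^5\log(2m)\,n$ isolated zeros.
\end{cor}

\begin{proof}
Every isolated zero is an isolated zero of an irreducible factor $P_i$, of bidegree $(n_i,m_i)$, say. A factor with $n_im_i=0$ has one zero. Otherwise the normalization of the curve $P_i=0$ has genus at most $m_in_i$, and $z$ and $w$ have degrees $m_i$ and $n_i$ on it. Apply Theorem \ref{thm:main} to the equation $w=\bar z$, interchanging the two functions if $n_i<m_i$. This gives at most $Cm^4\log(2m)(n_i+m_i+m_in_i)$ isolated zeros, and it remains to sum over $i$.
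\end{proof}

\begin{exm}
Consider $n$ point masses $M_j$ at distinct points $z_j$, in an external field whose deflection is a polynomial $A(z,\bar z)$ of degree $d$. The images of a source at $w$ solve the lens equation
\[
z-A(z,\bar z)-\sum_{j=1}^n\frac{M_j}{\bar z-\bar z_j}=w .
\]
After conjugating and clearing denominators, Corollary \ref{cor:poly} shows that there are $O_d(n)$ isolated images. The setting of \cite{KN} corresponds to $d\le1$.
\end{exm}

\section{Zeros and the Banach indicatrix}

\subsection{A bound on fragile solutions}\label{subs:setup}
Call the pair $(f,g)$ \emph{regular} if $f$ and $g$ have no common poles and $0$ is a regular value of $f-\bar g$. For a regular pair the function $s=df/dg$ is nonconstant, equation \eqref{eq:main} has finitely many solutions, and $|s|\neq1$ at each of them.

Let $Z\subset S$ consist of the poles and critical points of $f$ and $g$, together with the points where $s=1$. Let $\Sigma\subset\C$ consist of $0$, $1$ and all finite values of $f,g,\bar f,\bar g$ on $Z$. By the Riemann--Hurwitz formula,
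\begin{equation}\label{eq:sigma}
|\Sigma|\le C(n+\gamma).
\end{equation}
Put $\Omega=\C\setminus\Sigma$ and $\delta(w)=\dist(w,\Sigma)$, so that $\delta(\bar w)=\delta(w)$. The maps $f,g,\bar f,\bar g$ are unbranched coverings over $\Omega$, and $s$ omits $0,1,\infty$ on the corresponding preimages of $\Omega$. A \emph{standard disc} is a disc $D(w,\delta(w)/10)$ with $w\in\Omega$.

\begin{lem}\label{lem:necks}
The domain $\Omega$ is covered by at most $C|\Sigma|$ standard discs and at most $2|\Sigma|$ annuli
\[
A=\{w:\ t_0<\log|w-w_0|<t_1\},\qquad w_0\in\Sigma,
\]
on which $\frac12|w-w_0|\le\delta(w)\le|w-w_0|$. At most one of $t_0,t_1$ is infinite.
\end{lem}

We call these annuli \emph{necks}, and $t=\log|w-w_0|$ the \emph{height}. A connected covering of a neck of degree $d$ is a flat cylinder of circumference $2\pi d$ in the metric $|dw|/|w-w_0|$, and it inherits the height function. A \emph{band} of length $\ell$ is the part of a neck or cylinder where the height lies in a given interval of length $\ell$. Such a band in a neck is covered by $C(\ell+1)$ standard discs.

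\begin{lem}\label{lem:deep}
There is an absolute constant $K\ge100$ with the following property. Call a height, and any point at that height, \emph{deep} if $t_0+Km\le t\le t_1-Km$. Let $W$ be a component of $g^{-1}(A)$, and let $z_0\in W$ be a deep point with $|s(z_0)|\le1$. Then $|s-s(z_0)|\le1/100$ at all points of $W$ whose height is within $50m$ of a deep height.
\end{lem}

Both lemmas are proved in Section \ref{sec:misc}. A solution $z$ of \eqref{eq:main} is called \emph{fragile} if $g(z)\in\Omega$ and $\frac12\le|s(z)|<1$.

\begin{prop}\label{prop:fragile}
For a regular pair, the number $N$ of fragile solutions satisfies $N\le Cm^4\log(2m)\,|\Sigma|$.
\end{prop}

The proof occupies subsections \ref{subs:ind}--\ref{subs:end}. Let us first derive the main theorem.

\subsection{Proof of Theorem \ref{thm:main}}
The solution set of \eqref{eq:main} is a proper real analytic subset of $S$, so its image under $f$ misses some point of $\widehat\C$. Compose $f$ and $\bar g$ with a M\"obius map sending this point to infinity. Then $f$ and $g$ have no common poles. Put $h=f-\bar g$.

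Let $z_0$ be an isolated zero of $h$, and let $|\omega|=1$. The zero set of the harmonic function $\Im(\bar\omega h)$ contains an arc starting at $z_0$. On a short such arc $\bar\omega h$ is real and vanishes only at $z_0$. So for every small $\epsilon>0$, the map $h$ takes one of the values $\pm\epsilon\omega$ near $z_0$. By the theorems of Sard and Fubini we can choose $\omega$, and arbitrarily small $\epsilon$, such that both values are regular. Applying this to any finite set of isolated zeros, we see that at the cost of a factor $2$ we may assume the pair to be regular.

The map $h\colon S\to\widehat\C$ has degree $n-m$ and reverses orientation where $|s|<1$. Hence it has $n-m+2N_-$ zeros, where $N_-$ counts those with $|s|<1$. At most $m|\Sigma|$ zeros satisfy $g(z)\in\Sigma$. In view of Proposition \ref{prop:fragile} and \eqref{eq:sigma}, it remains to count the zeros with $g(z)\in\Omega$ and $|s(z)|<\frac12$.

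Any two zeros $z,z'$ satisfy $|f(z)-f(z')|=|g(z)-g(z')|$. Therefore distinct zeros cannot be joined by a path along which $|s|<1$ and which $g$ maps bijectively onto a segment.

Since $s$ omits three values, every branch of $s\circ g^{-1}$ has spherical derivative at most $C/\delta$. If $|s|<\frac12$ at a point $w$, then $|s|<1$ on $D(w,c\delta(w))$ for the same branch. The zeros under consideration are thus $c\delta$-separated on each branch, and at most $Cm$ of them lie over a standard disc. Outside the deep parts of the necks this gives at most $Cm^2|\Sigma|$ zeros.

Finally, suppose that a component $W$ of $g^{-1}(A)$, of degree $d$, contains a deep zero with $|s|<\frac12$. By Lemma \ref{lem:deep} and the segment criterion, each of the $4d$ sectors of $W$ of opening $\pi/2$ contains at most one deep zero. This gives at most $4m$ further zeros for each neck. \qed

\subsection{Sublevel sets of the complexified equation}\label{subs:ind}
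From now on the pair is regular. Set
\[
X=\{(a,b)\in S\times S:\ g(a)=\overline{f(b)}\in\Omega\},\qquad x(a,b)=g(a).
\]
The map $x\colon X\to\Omega$ is a covering of degree $mn$, and we give $X$ the complex structure which makes it holomorphic. For $\xi\in X$ and $\rho<\delta(x(\xi))$, let $B(\xi,\rho)$ be the lift through $\xi$ of the closed disc of radius $\rho$ about $x(\xi)$. The functions
\[
y_1=f(a),\qquad y_2=\overline{g(b)},\qquad E=y_1-y_2
\]
are holomorphic on $X$. The derivatives
\[
s_1=dy_1/dx=s(a),\qquad s_2=dy_2/dx=1/\overline{s(b)}
\]
do not vanish, and we put $\lambda=s_1/s_2$. The surface $X_0=X\setminus y_2^{-1}(\Sigma)$ is a finite union of compact Riemann surfaces with finitely many punctures. On $X_0$ define
\[
r=\min\Big(\delta(x),\frac{\delta(y_2)}{|s_2|}\Big),\qquad \Phi=\frac{|E|}{r|s_2|}.
\]
Since $-\log\delta$ is a maximum of harmonic functions on $\Omega$, the function $\log\Phi$ is subharmonic on $X_0$. Here we allow it to be identically $-\infty$ on some components.

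For a fragile solution $z$, we call the point $(z,z)\in X_0$ a \emph{source}. At a source $E=0$ and $\lambda=|s(z)|^2\in[\frac14,1)$. In particular, sources are simple zeros of $E$.

\begin{lem}\label{lem:koebe}
There is an absolute constant $c_0\in(0,\frac1{100})$ with the following property. If $\Phi(\xi)\le\frac12$ and $|\lambda(\xi)|\le2$, then $B(\xi,c_0r(\xi))\subset X_0$. On this disc $y_1$ and $y_2$ are injective, and each of the ratios $s_1/s_1(\xi)$, $s_2/s_2(\xi)$, $r/r(\xi)$ differs from $1$ by at most $1/100$.
\end{lem}

The lemma is proved in subsection \ref{subs:koebe}. Under its assumptions, put $\zeta=(x-x(\xi))/r(\xi)$ and $\tilde E=E/(r(\xi)s_2(\xi))$. Then for $|\zeta|\le c_0$,
\begin{equation}\label{eq:local}
\Big|\frac{d\tilde E}{d\zeta}-(\lambda(\xi)-1)\Big|\le\frac{3}{100},\qquad \tfrac12|\tilde E|\le\Phi\le2|\tilde E|.
\end{equation}

Fix $\eta=c_0/1000$. Let $T$ be the union of those components of $\{\Phi<\eta\}$ which contain sources, and define $T'$ in the same way from $\{\Phi<20\eta\}$. The closure of $T$ in $X_0$ lies in $T'$.

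\begin{prop}\label{prop:ind}
We have $\frac15<|\lambda|<\frac32$ on $T'$. There is an injective antiholomorphic map $\theta\colon T'\to X$ which fixes the sources and satisfies $x\circ\theta=\bar y_2$. For all $w\in\Omega$,
\begin{equation}\label{eq:ind}
\beta(w,x|_{T'})\le m^2,\qquad \beta(w,x|_{\theta(T')})\le m^2 .
\end{equation}
\end{prop}

\begin{proof}
If the first claim fails, some $\xi\in T'$ has $|\lambda(\xi)|\in\{\frac15,\frac32\}$, and so $|\lambda(\xi)-1|\ge\frac12$. By \eqref{eq:local}, on the circle $|\zeta|=c_0$ we have $\Phi\ge\frac12(0.47c_0-20\eta)>20\eta$. Hence the component of $T'$ through $\xi$ lies inside this circle. There $|\lambda|$ differs from $|\lambda(\xi)|$ by at most three percent, so the component contains no source. This is a contradiction.

Thus Lemma \ref{lem:koebe} applies at every $\xi=(a,b)\in T'$. By Koebe's one-quarter theorem, the image of $B=B(\xi,c_0r)$ under $y_i$ contains the disc about $y_i(\xi)$ of radius $c_0r|s_2|/20$, for $i=1,2$. This radius exceeds $|E(\xi)|$. So there are unique points $\xi^*,\xi^{**}\in B$, both interior, with
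\[
y_1(\xi^*)=y_2(\xi),\qquad y_2(\xi^{**})=y_1(\xi).
\]
Let $a^*$ be the first coordinate of $\xi^*$, and $b^{**}$ the second coordinate of $\xi^{**}$. Two inverse branches of $g$, or of $\bar f$, on the disc $D(x(\xi),\delta(x(\xi)))$ coincide as soon as their images meet. Consequently, once $x(\xi)$ is known, $a^*$ determines $a$, and $b^{**}$ determines $b$.

Define $\theta(a,b)=(b,a^*)$. This point lies in $X$, because $g(b)=\overline{f(a^*)}=\overline{y_2(\xi)}\in\Omega$. The map $\theta$ is continuous by the implicit function theorem, and it is antiholomorphic since $x\circ\theta=\bar y_2$. It fixes the sources. It is injective, because $b$ determines $x(\xi)$ and then $a^*$ determines $a$.

Given $y_2(\xi)$, there are at most $m$ choices for $b$, and then at most $m$ choices for $a\in g^{-1}(\overline{f(b)})$. This is the second inequality in \eqref{eq:ind}. Given $x(\xi)$, there are at most $m$ choices for $a$, and then at most $m$ choices for $b^{**}\in g^{-1}(\overline{f(a)})$. Since $b^{**}$ determines $b$, the first inequality follows.
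\end{proof}

\subsection{A measure on the level curve}\label{subs:measure}
Put $u=\log(\Phi/\eta)$ and $u^+=\max(u,0)$. On $T$ the function $-u$ is positive and superharmonic, with a logarithmic pole at each source. Hence $T$ has Green functions. By the Riesz decomposition, the sum $v$ of the Green functions with poles at the sources satisfies $0\le v\le-u$. We extend $v$ by zero to $X_0$; the extension is continuous across $\partial T$.

Let $\mu$ be the sum of the harmonic measures of $T$ seen from the sources. Brownian motion in $T$ exits almost surely, and it does not hit the punctures. So $\mu$ is carried by $\partial T\subset X_0$, and
\begin{equation}\label{eq:mass}
\mu(\partial T)=N .
\end{equation}
Away from the sources we have $\Delta v=2\pi\mu$.

The function $u^+-v$ is subharmonic on $X_0$. This is clear in $T$ and outside $\overline T$. Moreover $u^+-v\ge u$ everywhere, with equality on $\partial T$, so at the points of $\partial T$ it inherits the sub-mean value inequality from $u$. It follows that $2\pi\mu\le\Delta u^+$. For every smooth $\psi\ge0$ with compact support in $X_0$ we obtain
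\begin{equation}\label{eq:test}
2\pi\int\psi\,d\mu\le\int u^+|\Delta\psi| .
\end{equation}

Split $\partial T$ according to which of the two terms defines $r$:
\[
\Gamma_{\mathrm{id}}=\partial T\cap\{r=\delta(x)\},\qquad
\Gamma_\theta=\partial T\cap\{r|s_2|=\delta(y_2)\}.
\]
The two parts can be treated together. Let $\iota$ be either the identity or $\theta$, and write
\[
U=\iota(T),\qquad U'=\iota(T'),\qquad \Gamma=\iota(\Gamma_\iota),\qquad \nu=\iota_*(\mu|_{\Gamma_\iota}).
\]
By conformal invariance, $\nu$ is the restriction to $\Gamma$ of the sum of the exit distributions from $U$ of Brownian motions started at the sources.

\begin{lem}\label{lem:density}
The following statements hold.
\begin{enumerate}
\item[(i)] For every standard disc $D$ we have $\nu(x^{-1}(D))\le Cm^2$.
\item[(ii)] If $A$ is a neck, a band of length $\ell$ in a component of $x^{-1}(A)$ of degree $d$ has $\nu$-measure at most $Cd(\ell+1)$.
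\item[(iii)] Every $\xi'\in\Gamma$ is joined to the boundary of $B_{\xi'}=B(\xi',\eta\,\delta(x(\xi'))/10)$ by a continuum disjoint from $U$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\xi'=\iota(\xi)$ with $\xi\in\Gamma_\iota$. By \eqref{eq:local} we have $\Phi\le10\eta$ on $B(\xi,\eta r)$, so this disc lies in $T'$. Then \eqref{eq:test} gives $\mu(B(\xi,\eta r/2))\le C$. By the definition of $\Gamma_\iota$ and Koebe's theorem, $\iota(B(\xi,\eta r/2))$ contains $B_{\xi'}$. Thus
\begin{equation}\label{eq:ball}
B_{\xi'}\subset U',\qquad \nu(B_{\xi'})\le C .
\end{equation}
By the maximum principle, the component of $\{\Phi\ge\eta\}\cap B(\xi,\eta r)$ containing $\xi$ reaches the boundary of this disc. Its image under $\iota$ gives (iii).

To prove (i), choose a maximal set of points $\xi'\in\Gamma\cap x^{-1}(D)$ for which the concentric discs $\frac15B_{\xi'}$ are disjoint. The discs $B_{\xi'}$ then cover $\Gamma\cap x^{-1}(D)$. Each $\frac15B_{\xi'}$ lies in $U'\cap x^{-1}(2D)$ and has area at least $c$ in the metric $|dx|/\delta(x)$. By \eqref{eq:ball}, \eqref{eq:area} and \eqref{eq:ind},
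\[
\nu(x^{-1}(D))\le C\int_{2D}\beta(w,x|_{U'})\,\delta(w)^{-2}\,dA(w)\le Cm^2 .
\]
Statement (ii) follows from \eqref{eq:ball} by the same covering argument, since over a neck the discs $B_{\xi'}$ have flat radius comparable to $1$.
\end{proof}

Lemma \ref{lem:density} controls $\nu$ except in the necks, whose lengths are not bounded in terms of $n$. We first deal with the parts of the necks which contain sources.

\begin{lem}\label{lem:cores}
For every neck $A$ there are components of $x^{-1}(A)$ of total degree at most $m^2$, and in each of them a compact band, called its \emph{core}, with the following properties. The cores contain all deep sources over $A$, and their union has $\nu$-measure at most $Cm^2$.
\end{lem}

\begin{proof}
Let $W$ be a component of $g^{-1}(A)$, of degree $d$, which contains deep fragile solutions. Let $t_-$ and $t_+$ be the smallest and the largest of their heights. Let $z_0$ be such a solution at height $t_-$, and put $s_0=s(z_0)$. Write
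\[
G=g-w_0,\qquad F=f-\bar w_0,
\]
so that $F=\bar G$ at every solution.

\smallskip
\emph{Step 1: $F$ is close to $s_0G$.} We have $d(F-s_0G)=(s-s_0)\,dG$, and $|F-s_0G|\le2e^{t_-}$ at $z_0$. To reach a point of $W$ at height $t\in[t_-,t_++40]$ from $z_0$, descend radially to height $t_--\log m$, go around the cylinder, and ascend radially. The $G$-image of this path has length at most $5e^{t_-}+e^t$. By Lemma \ref{lem:deep},
\[
|F-s_0G|\le 3e^{t_-}+e^t/100 .
\]
On the band $Q\subset W$ of heights $[t_-+10,\,t_++40]$ we therefore have $|F-s_0G|\le|G|/50$. In particular,
\begin{equation}\label{eq:FG}
\big|\log|F|-\log|G|\big|\le1\quad\text{on }Q .
\end{equation}
Thus $Q$ lies in a single component $W'$ of $\bar f^{-1}(A)$. A circle of constant height in $Q$ is a simple closed curve in $W'$ along which $F$ winds $d$ times, so $W'$ also has degree $d$. The band $\{t_-+11<\log|F|<t_++39\}$ of $W'$ is connected, meets $Q$, and misses $\partial Q$. Hence
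\begin{equation}\label{eq:inQ}
W'\cap\{t_-+11<\log|F|<t_++39\}\subset Q .
\end{equation}

\smallskip
\emph{Step 2: every deep fragile solution $z\in W$ lies in $W'$.} We may assume that $z\notin Q$, so that its height is less than $t_-+10$. Two closed half-planes bounded by lines through the origin share a direction. So there is $\omega$ with $|\omega|=1$ such that $\Re(\omega\overline{G(z)})\ge0$ and $\Re(s_0\omega\overline{F(z)})\ge0$. Follow the lift of the ray $G(z)+\rho\omega$, $\rho\ge0$, from $z$ until it reaches $Q$. Along this path the height increases, $|F|\le e^{t_-+12}$, and
\[
|F|\ge\max(|F(z)|,\rho/2)-\rho/100\ge|F(z)|/2 .
\]
The path therefore stays in $\bar f^{-1}(A)$, and $z\in W'$.

\smallskip
\emph{Step 3: the cores.} The set $Y=X\cap(W\times W')$ is a union of components of $x^{-1}(A)$ of total degree $d^2$. As their cores we take the bands of heights $[t_-,t_+]$. By Step 2, they contain all deep sources coming from $W$. By Lemma \ref{lem:density}(ii), the part of the cores below height $t_-+30$ has measure at most $Cd^2$.

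Let $(a,b)\in Y$ have height $t\in[t_-+20,\,t_++30]$. Then $a\in Q$, and $b\in Q$ by \eqref{eq:inQ}. By \eqref{eq:FG}, both $|y_1-\bar w_0|$ and $|y_2-\bar w_0|$ are comparable to $e^t$. So are $\delta(x)$ and $\delta(y_2)$, while $|s_2|$ is comparable to $1$. Hence $(a,b)\in X_0$ and $\Phi(a,b)\le C$. Applying \eqref{eq:test} on $Y$ to a cut-off function of the height, we get
\begin{equation}\label{eq:core}
\mu\big(Y\cap\{t_-+21\le t\le t_++29\}\big)\le Cd^2 .
\end{equation}
This bounds the measure of the rest of the cores when $\iota$ is the identity.

For $\iota=\theta$, suppose that $\theta(a,b)=(b,a^*)\in Y$ has height in $[t_-+30,\,t_+]$. Then $b\in Q\subset W'$, and $a^*\in Q\subset W$ by \eqref{eq:inQ}. By \eqref{eq:FG}, the point $g(a)=\overline{f(b)}$ has height in $[t_-+29,\,t_++1]$. The points $a$ and $a^*$ lie on the same branch of $g^{-1}$ over the disc of radius $c_0\delta(g(a))$ about $g(a)$, and this disc is contained in $A$. So $a\in W$, and $(a,b)$ belongs to the set in \eqref{eq:core}.

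In both cases the cores in $Y$ have measure at most $Cd^2$. It remains to sum over $W$, using $\sum d^2\le m^2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:fragile}}\label{subs:end}
We shall show that, for each of the two choices of $\iota$,
\begin{equation}\label{eq:goal}
\nu(X)\le Cm^4\log(2m)\,|\Sigma|+N/4 .
\end{equation}
Since $\partial T=\Gamma_{\mathrm{id}}\cup\Gamma_\theta$, adding the two inequalities and using \eqref{eq:mass} proves the proposition.

The reason for \eqref{eq:goal} is that, by \eqref{eq:ind}, the set $U$ is narrow in the necks. A Brownian path in $U$ therefore cannot travel far alongside the boundary. Put $k=m^2$. A \emph{block} is a band of length $k$ in a cylinder, and its \emph{triple} is the concentric band of length $3k$. The next lemma is proved in subsection \ref{subs:kill}.

\begin{lem}\label{lem:kill}
Let $W$ be a component of $x^{-1}(A)$ of degree $d$, and let $Q$ be a block whose triple lies in $W$. Start a Brownian motion on the middle circle of $Q$. The probability that it meets $W\setminus U$ before leaving the triple is at least
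\begin{enumerate}
\item[(a)] an absolute constant $c_1>0$, if $U$ fills at most half of the area of $Q$;
\item[(b)] $c(M)/\log(2k)$, if $Q$ meets $\Gamma$ and $d\le Mk$. Here $c(M)>0$ depends only on $M$.
\end{enumerate}
\end{lem}

Fix an integer $J_0$ with $2(1-c_1)^{J_0}\le\frac14$, and put $J_1=3(2J_0+1)$. The \emph{collar} of a neck $A$ consists of the points whose height is within $Km+J_1k$ of $t_0$ or $t_1$. It is covered by $Ck$ standard discs.

Suppose that $A$ is larger than its collar. In each component $W$ of $x^{-1}(A)$, consider the $J_1$ consecutive blocks of deep points adjacent to each finite end of the deep part. Call these the \emph{outer blocks}. We say that $W$ is \emph{sparse} if it has no core and $U$ fills at most half of each outer block.

By \eqref{eq:ind}, the components in which $U$ fills more than half of the block at a given position have total degree at most $2k$. Together with Lemma \ref{lem:cores}, this shows that the non-sparse components over $A$ have total degree at most
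\begin{equation}\label{eq:width}
Mk,\qquad M=4J_1+1 .
\end{equation}
Fix an integer $J\le C\log(2k)$ with $2(1-c(M)/\log(2k))^J\le\frac14$.

Remove the core, if there is one, from the interior of the deep part of $W$. What remains consists of at most two open bands $V$, which contain no sources. At each finite end of each $V$ we now construct a \emph{barrier}.

\smallskip
\noindent\textbf{Case I: $W$ is sparse.} The barrier consists of the outer blocks at this end, grouped into $2J_0+1$ triples. Its middle circle is called a \emph{gate}. This barrier lies over the collar.

\smallskip
\noindent\textbf{Case II: $W$ is not sparse.} Cut $V$ into blocks, starting from the given end. Repeatedly select the first block which meets $\Gamma$ and whose triple lies in $\overline V$ without overlapping the triples selected before. If $2J+1$ blocks can be selected, the barrier is the band extending from the given end through the last of these triples. Its gate is the middle circle of the $(J+1)$-st selected block. If the selection stops earlier, the barrier is all of $V$ and has no gate. In either situation, the part of $\Gamma$ in the barrier is covered by $CJ$ bands of length $k$.

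\smallskip
Let $\mathcal G\subset X$ be the union of the following sets: the preimages of the standard discs from Lemma \ref{lem:necks}, the preimages of the collars, the cores, and the barriers. By Lemmas \ref{lem:density} and \ref{lem:cores} and by \eqref{eq:width},
\begin{equation}\label{eq:good}
\nu(\mathcal G)\le C\,(k+k^2+k+Jk^2)\,|\Sigma|\le Cm^4\log(2m)\,|\Sigma| .
\end{equation}

A path which starts on a gate and leaves the corresponding barrier must cross all the triples on one side of the gate. There are $J_0$ of them in Case I and $J$ in Case II. Apply Lemma \ref{lem:kill} and the strong Markov property at the first visits to their middle circles. By the choice of $J_0$ and $J$, a Brownian motion started on a gate gets out of the barrier without leaving $U$ with probability at most $\frac14$.

Now start a Brownian motion at a source, and suppose that it exits $U$ at a point outside $\mathcal G$. This point lies in one of the bands $V$, beyond the barrier at each finite end of $V$. As $V$ contains no sources, the path must have crossed a gate. Consider the first time at which it meets any gate. The barrier of that gate is contained in $\mathcal G$, so the path must afterwards get out of this barrier without leaving $U$. This has probability at most $\frac14$.

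Summing over the sources, we obtain $\nu(X\setminus\mathcal G)\le N/4$. Together with \eqref{eq:good}, this gives \eqref{eq:goal}. \qed

\section{Miscellaneous proofs}\label{sec:misc}

\subsection{Proof of Lemma \ref{lem:necks}}
This is a version of the usual thick--thin decomposition. Call a nonempty set $Q\subset\Sigma$ a \emph{cluster} if $\diam Q<\dist(Q,\Sigma\setminus Q)$. Any two clusters are nested or disjoint. Indeed, points $o\in Q\cap Q'$, $a\in Q\setminus Q'$ and $a'\in Q'\setminus Q$ would satisfy $|o-a|<|o-a'|<|o-a|$. So there are fewer than $2|\Sigma|$ clusters. For each of them choose $w_0\in Q$ and put
\[
A_Q=\{w:\ 2\diam Q<|w-w_0|<\tfrac12\dist(Q,\Sigma\setminus Q)\}.
\]
The nonempty sets $A_Q$ are the necks. The bounds on $\delta$ follow from the triangle inequality. Since $|\Sigma|\ge2$, no neck has two infinite ends.

Suppose that $w\in\Omega$ lies in no neck, and write $\delta=\delta(w)$. The set $Q=\Sigma\cap D(w,10\delta)$ has diameter at least $\delta/10$, since otherwise it would be a cluster with $w\in A_Q$.

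Use the farthest-point ordering $\sigma_1,\sigma_2,\dots$ of $\Sigma$ (cf.\ \cite{Go}). That is, $\sigma_j$ maximizes the distance $\rho_j$ to $\{\sigma_1,\dots,\sigma_{j-1}\}$, and $\rho_1=\infty$. Every point of $\Sigma$ lies within $\delta/40$ of some $\sigma_j$ with $\rho_j\ge\delta/40$. Hence $D(w,11\delta)$ contains two such points, and the later one has $\rho_j\le22\delta$. Thus for some $j\ge2$,
\[
|w-\sigma_j|\le440\rho_j,\qquad \delta(w)\ge\rho_j/22 .
\]
For each $j$, the set defined by these inequalities is covered by $C$ standard discs. \qed

\subsection{Proof of Lemma \ref{lem:deep}}
Let $Q\subset W$ be a compact band which contains $z_0$ and whose heights are within $50m$ of deep heights. The circumference of $W$ is at most $2\pi m$, and $Q$ is at distance at least $Km/2$ from the ends of $W$. So both boundary circles of $Q$ have hyperbolic length at most $C/K$ in $W$.

The hyperbolic metric of $\C\setminus\{0,1\}$ dominates a multiple of the spherical metric. By the Schwarz--Pick lemma, $s(\partial Q)$ is therefore contained in two closed spherical discs of radius $C/K$. Since $s$ is an open map, the complement of these discs, which is connected, is either contained in $s(Q)$ or disjoint from it. For large $K$ this complement contains one of the omitted values $0,1,\infty$. Hence the connected set $s(Q)$ lies in the union of the two discs and has spherical diameter at most $C/K$. As $|s(z_0)|\le1$, the lemma follows for large $K$. \qed

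\subsection{Proof of Lemma \ref{lem:koebe}}\label{subs:koebe}
Let $\xi=(a,b)$, and evaluate all quantities at $\xi$. We have $|E|\le\delta(y_2)/2$, so $y_1\in\Omega$ and $\delta(y_1)/|s_1|\ge r/4$.

Consider the branch of $g^{-1}$ on $D(x,\delta(x))$ and the branch of $f^{-1}$ on $D(y_1,\delta(y_1))$ which send the centres to $a$. Both take values in $S\setminus Z$, whose universal covering is a disc or a plane. Lift them to univalent maps $\alpha_1$ and $\alpha_2$ into $\C$ with the same value at the centres. Their derivatives there satisfy $|\alpha_2'|=|\alpha_1'|/|s_1|$.

By the one-quarter theorem, the image of $\alpha_2$ contains the disc of radius $r|\alpha_1'|/16$ about the common value. By the growth theorem, $\alpha_1$ maps $D(x,r/64)$ into this disc. Hence $y_1=\alpha_2^{-1}\circ\alpha_1$ is a univalent function of $x$ on $D(x,r/64)$. The same argument at the point $b$, with $f$ and $g$ interchanged, applies to $y_2$.

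Now let $c_0$ be small. The distortion theorem shows that $s_i/s_i(\xi)=1+O(c_0)$ on $B(\xi,c_0r)$. On this disc $x$ changes by at most $c_0\delta(x)$, and $y_2$ by $O(c_0)\delta(y_2)$. Since $\delta$ is $1$-Lipschitz, the remaining assertions follow. \qed

\subsection{Proof of Lemma \ref{lem:kill}}\label{subs:kill}
Lift everything to the universal covering of $W$, where the triple of $Q$ becomes a strip of width $3k$.

(a) Let $R$ be the rectangle centred at the starting point which has the same heights as $Q$ and angular length $16\pi k$. If $d\ge8k$, then the interior of $R$ embeds in $W$ and covers its projection to the neck $8k$ times. By \eqref{eq:ind}, $U$ then fills at most $\frac18$ of $R$. If $d<8k$, then at least half of $R$ is tiled by copies of $Q$. In both cases the complement of $U$ fills at least a quarter of $R$. By scaling, Brownian motion killed outside the strip has density at least $c/k^2$ on $R$ at time $k^2$. This proves (a).

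(b) By Lemma \ref{lem:density}(iii), there is an absolute constant $\rho\in(0,\frac14)$ such that any point $\xi\in Q\cap\Gamma$ is joined to the circle of flat radius $\rho$ about it by a continuum disjoint from $U$. Some lift of $\xi$ lies within distance $C(M+1)k$ of the starting point. By scaling, the motion comes within $k/4$ of this lift before leaving the strip with probability at least $c(M)$. It then comes within $\rho/2$ before reaching distance $k/2$ with probability at least $\log2/\log(k/\rho)$. From there, with probability at least $c$, it makes a loop around $\xi$ inside the disc of radius $\rho$. Such a loop meets the continuum, which proves (b). \qed

\end{document}
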